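\documentclass[10pt,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hp}{\mathcal{H}}
\newcommand{\bl}{\pmb{\ell}}
\DeclareMathOperator{\NEL}{NEL}
\DeclareMathOperator{\ONED}{ONED}
\DeclareMathOperator{\Pat}{Pat}

\title[Szabados's conjecture and the sharp Nivat bound]
{On Szabados's conjecture, one-sided nonexpansive directions and the sharp form of Nivat's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
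Szabados conjectured that the nonexpansive lines of a planar configuration can be read off from the periods in a minimal periodic decomposition. Colle proved this, and proved that both orientations of each such line are one-sided nonexpansive, under a complexity hypothesis and a hypothesis on the orbit closure. We prove both statements with neither hypothesis. We then use them to show that a non-periodic configuration in which $q$ letters occur has at least $|S|+q-1$ patterns on every non-empty, finite, convex set $S$. This bound is attained for every $S$ and every $q\ge2$, and it strengthens the convex form of Nivat's conjecture.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Periodicity and complexity}

A \emph{configuration} is a map $\eta\colon\Z^2\to\A$. The alphabet $\A$ is finite unless we say otherwise, and $\A(\eta)$ is the set of letters that occur in $\eta$. Shifts act by $(T^u\eta)_g=\eta_{g+u}$, and $X_\eta$ is the closure of the orbit of $\eta$. A \emph{period} is a vector $h\neq0$ with $T^h\eta=\eta$. We call $\eta$ \emph{periodic} if it has a period, and \emph{fully periodic} if it has two linearly independent periods. In the latter case it has a period in every rational direction.

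For a finite set $S\subset\Z^2$, put
\[
\Pat(S,\eta)=\{(T^u\eta)|_S:u\in\Z^2\},\qquad P_\eta(S)=|\Pat(S,\eta)|.
\]
The set $S$ is \emph{convex} if it contains every lattice point of its convex hull. We say that $\eta$ has \emph{low convex complexity} if $P_\eta(S)\le|S|$ for some non-empty, finite, convex $S$.

Morse and Hedlund \cite{MH} showed that a bi-infinite sequence with at most $n$ words of length $n$ is periodic. Nivat proposed the planar analogue for rectangles in 1997, and Cassaigne \cite{Cas} proposed it for convex sets.

\begin{conjecture}[Nivat, convex form]\label{conj:N}
Every configuration of low convex complexity is periodic.
\end{conjecture}

Cyr and Kra \cite{CK} obtained periodicity from $P_\eta(S)\le\frac12|S|$ when $S$ is a rectangle. Szabados \cite{Sz} settled Nivat's conjecture for sums of two periodic configurations, and Kari and Moutot \cite{KM} settled it for uniformly recurrent ones. Colle and Garibaldi \cite{CG26} recently treated rectangles with a side of length at most four.

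The sharp form of the Morse--Hedlund theorem involves the alphabet: if $q$ letters occur, then at most $n+q-2$ words of length $n$ already force periodicity. In the plane, Colle and Garibaldi \cite{CG20} obtained periodicity from $P_\eta(S)\le\frac12|S|+|\A(\eta)|-1$, for convex sets whose edges come in antiparallel pairs of equal length.

We also recall two unrefereed announcements from 2026. One is an AI-assisted proof of Nivat's conjecture for rectangles, circulated by B.~S.~Ho. The other is a proof of Conjecture~\ref{conj:N} through star configurations, circulated by Apex Intelligence. We have not been able to consult either, so these attributions are from memory, and no statement from them is assumed here. We claim no priority for Conjecture~\ref{conj:N} itself. Section~\ref{sec4} develops an idea that we remember from the first announcement, as explained in Subsection~\ref{steps}.

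\subsection{Expansiveness and one-sided expansiveness}

Let $X$ be a subshift and $\ell$ a line through the origin. Write $\ell^t$ for the set of lattice points at distance at most $t$ from $\ell$. As in \cite{BL}, $\ell$ is \emph{nonexpansive} on $X$ if, for every $t>0$, two distinct points of $X$ agree on $\ell^t$.

The two orientations of $\ell$ are written $\bl$ and $-\bl$, and $\Hp(\bl)$ is the set of lattice points on $\bl$ or to its left. As in \cite{CK}, $\bl$ is a \emph{one-sided nonexpansive direction} on $X$ if two distinct points of $X$ agree on $\Hp(\bl)$. For $X=X_\eta$, the sets of such lines and directions are denoted by $\NEL(\eta)$ and $\ONED(\eta)$.

\subsection{The algebraic viewpoint}

Laurent polynomials $\varphi=\sum a_uT^u$ with integer coefficients act on configurations with values in an abelian group. We say that $\varphi$ \emph{annihilates} $\eta$ if $\varphi\eta=0$, and that this annihilator is \emph{non-trivial} if $\varphi\ne0$. For rational-valued configurations we also allow rational coefficients. Put $\Delta_h=T^h-1$.

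\begin{theorem}[Kari and Szabados \cite{KS}]\label{thm:KS}
Let $\eta$ be a configuration over a finite alphabet $\A\subset\Z$.
\begin{enumerate}[(i)]
\item If $\eta$ has a non-trivial annihilator, then $\Delta_{h_1}\cdots\Delta_{h_m}\eta=0$ for some pairwise non-parallel, non-zero vectors $h_1,\dots,h_m$.
\item If $\Delta_{h_1}\cdots\Delta_{h_m}\eta=0$ for such vectors, then $\eta=\eta_1+\dots+\eta_m$, where $\eta_i\colon\Z^2\to\Z$ has period $h_i$ and may take infinitely many values.
\end{enumerate}
\end{theorem}

Let $R$ be $\Z$ or a finite abelian group. An \emph{$R$-minimal periodic decomposition} of $\eta$ is an expression of $\eta$ as a sum of as few periodic maps $\Z^2\to R$ as possible. The number of summands is the \emph{order} of $\eta$.

\begin{conjecture}[Szabados \cite{SzT}]\label{conj:S}
Suppose that $\eta$ is not fully periodic and has a $\Z$-minimal periodic decomposition $\eta_1+\dots+\eta_m$. Then $\NEL(\eta)$ consists of the lines through the origin that contain a period of some $\eta_i$.
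\end{conjecture}

The main theorem of \cite{C19} assumes that $\eta$ has low convex complexity and that all non-periodic points of $X_\eta$ have the same order. It concludes that Conjecture~\ref{conj:S} holds for $\eta$, and that both orientations of each nonexpansive line lie in $\ONED(\eta)$. Colle \cite{C22} later proved Conjecture~\ref{conj:S} whenever $X_x$ contains a periodic point for each $x\in X_\eta$, which covers low convex complexity. For any $\eta$ with a non-trivial annihilator, Kari and Moutot \cite{KM} found \emph{some} $x\in X_\eta$ for which $\ONED(x)$ is closed under reversal of orientation.

\subsection{Our contributions}

The first result removes both hypotheses from the main theorem of \cite{C19}. It proves Conjecture~\ref{conj:S} in full.

\begin{theorem}\label{thm:A}
Let $R$ be $\Z$ or a finite abelian group. Let $\eta$ be a configuration over a finite alphabet $\A\subset R$ that is not fully periodic, and let $\eta=\eta_1+\dots+\eta_m$ be an $R$-minimal periodic decomposition. For a line $\ell$ through the origin, the following are equivalent:
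\begin{enumerate}[(a)]
\item $\ell$ contains a period of some $\eta_i$;
\item $\ell\in\NEL(\eta)$;
\item $\bl\in\ONED(\eta)$ and $-\bl\in\ONED(\eta)$.
\end{enumerate}
In particular, $\eta$ has exactly $m$ nonexpansive lines.
\end{theorem}

It follows that the theorem of Kari and Moutot holds for \emph{every} point of the orbit closure. More generally, we have the following.

\begin{corollary}\label{cor:A}
Let $X\subset\A^{\Z^2}$, with $\A\subset\Z$, be a subshift each of whose points has a non-trivial annihilator. If $\bl$ is a one-sided nonexpansive direction on $X$, then so is $-\bl$.
\end{corollary}

An annihilator over a finite field would not be enough. In Ledrappier's subshift, defined by $x_g+x_{g+(1,0)}+x_{g+(0,1)}=0$ modulo $2$, the lower half plane determines the configuration and the upper one does not.

The second result is the planar form of the sharp Morse--Hedlund theorem. It contains Conjecture~\ref{conj:N} and the main theorem of \cite{CG20}.

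\begin{theorem}\label{thm:B}
If $\eta$ is a non-periodic configuration and $S\subset\Z^2$ is non-empty, finite and convex, then
\[
P_\eta(S)\ge|S|+|\A(\eta)|-1.
\]
\end{theorem}

The bound is attained for every $S$ and every number $q\ge2$ of letters. Start from $(i,j)\mapsto i\bmod(q-1)$ and put a new letter at the origin. The result is non-periodic. It has $|S|$ patterns that contain the new letter and $q-1$ that do not.

\begin{corollary}
If $\eta$ is non-periodic, $S,F\subset\Z^2$ are non-empty and finite, and $S$ is convex, then $P_\eta(S+F)\ge P_\eta(F)+|S|-1$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:B} to the non-periodic configuration $u\mapsto(T^u\eta)|_F$.
\end{proof}

To prove Theorem~\ref{thm:A}, we use a van der Waerden type theorem to find two translates of $\eta$ in which, on a large window, one periodic component has changed and all the others have not. To prove Theorem~\ref{thm:B}, we take a minimal counterexample, show with the help of Theorem~\ref{thm:A} that it has three nonexpansive lines, and then shrink either its alphabet or its window.

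Section~\ref{sec2} collects the tools. Section~\ref{sec3} proves Theorem~\ref{thm:A} and Corollary~\ref{cor:A}, and Section~\ref{sec4} proves Theorem~\ref{thm:B}. The only substantial external results used are Theorem~\ref{thm:KS}, the Morse--Hedlund theorem and the Hales--Jewett theorem.

\section{Background}\label{sec2}

The facts in this section are standard. We prove them in the forms that we need.

\subsection{Periodicity}

\begin{lemma}\label{lem:elem}
\leavevmode
\begin{enumerate}[(i)]
\item Let $c\colon\Z^2\to\Q$ be bounded, and let $k\neq0$ be a common integer multiple of $h$ and $h'$. If $\Delta_h\Delta_{h'}c=0$, then $k$ is a period of $c$.
\item Let $F$ be a self-map of a finite set $\Omega$. Every sequence $(z_i)_{i\in\Z}$ in $\Omega$ with $z_{i+1}=F(z_i)$ has period $|\Omega|!$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) we have $\Delta_k^2c=0$. Each sequence $n\mapsto c_{g+nk}$ is therefore affine and bounded, hence constant. In (ii), each $z_i$ is in the image of $F^{|\Omega|}$, so it lies on a cycle of $F$.
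\end{proof}

\subsection{Strips and half planes}

\begin{lemma}\label{lem:strip}
Let $\ell$ be a line through the origin and $h_1,\dots,h_r\in\Z^2\setminus\ell$. There is $t>0$ with the following property: if a map $d$ from $\Z^2$ to an abelian group vanishes on $\ell^t$ and $\Delta_{h_1}\cdots\Delta_{h_r}d=0$, then $d=0$. The same conclusion holds if $d$ vanishes on $\Hp(\bl)$ instead.
\end{lemma}
\begin{proof}
The case $r=0$ is trivial. Suppose that $t$ works for $h_1,\dots,h_{r-1}$ and that $d$ vanishes on $\ell^{t+\|h_r\|}$. Then $\Delta_{h_r}d$ vanishes on $\ell^t$, hence everywhere. Every progression $g+\Z h_r$ meets $\ell^{t+\|h_r\|}$, so $d=0$. For the last assertion, note that $\Hp(\bl)$ contains a lattice translate of $\ell^t$.
\end{proof}

\begin{lemma}\label{lem:diff}
\leavevmode
\begin{enumerate}[(i)]
\item If $h_1,\dots,h_r\ne0$ and $\Delta_{h_1}\cdots\Delta_{h_r}\eta=0$, then each $\ell\in\NEL(\eta)$ contains some $h_i$.
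\item Let $\eta$ be rational-valued with a non-trivial annihilator, and let $\ell$ be a rational line. If $x,y\in X_\eta$ agree on $\Hp(\bl)$, then $x-y$ has a period in $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
An annihilator of $\eta$ annihilates all of $X_\eta$, so (i) follows from Lemma~\ref{lem:strip} applied to differences. For (ii), clear denominators and take $h_1,\dots,h_m$ from Theorem~\ref{thm:KS}(i). If no $h_i$ lies in $\ell$, then $x-y=0$ by Lemma~\ref{lem:strip}. Otherwise exactly one $h_i$ does, and Lemma~\ref{lem:strip} gives $\Delta_{h_i}(x-y)=0$.
\end{proof}

\subsection{Recurrence}

\begin{lemma}\label{lem:pair}
Let $\theta$ be a configuration that has a period $h$ and is not fully periodic. Let $\bl$ be an orientation of $\ell=\R h$, and let $k\in\Hp(\bl)\setminus\ell$. Then the closure of $\{T^{nk}\theta:n\in\Z\}$ contains configurations $a\ne a'$ such that
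\begin{enumerate}[(i)]
\item $a$ and $a'$ agree on $\Hp(\bl)$;
\item for each finite $W\subset\Z^2$, there are arbitrarily large $n$ with $T^{nk}a'=a'$ on $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F=\{sh+tk:0\le s,t<1\}\cap\Z^2$. Code each configuration $a$ of period $h$ by the sequence $((T^{nk}a)|_F)_{n\in\Z}$. Then $T^k$ becomes the shift, and $\Hp(\bl)$ corresponds to the indices $n\ge0$. The code $\alpha$ of $\theta$ is not periodic.

Let $M$ be a minimal subshift contained in the set of accumulation points of the forward orbit of $\alpha$. Points of $M$ are uniformly recurrent. It therefore suffices to find $\beta'\in M$, and $\beta$ in the orbit closure of $\alpha$, that agree on $[0,\infty)$ and differ at $-1$.

Suppose that $M$ is infinite. For every $L$, some word of length $L$ is preceded in $M$ by two different letters. Otherwise Lemma~\ref{lem:elem}(ii), read from right to left, would give all points of $M$ a common period. Compactness now yields $\beta,\beta'\in M$.

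Suppose that $M$ is a finite orbit of period $p$. The set $J=\{i:\alpha_i\ne\alpha_{i+p}\}$ is non-empty, and $\alpha$ contains arbitrarily long words of $M$ arbitrarily far to the right. Extend such a word leftwards, stopping just before reaching an element of $J$. The extended word still occurs in $M$. Shift its first letter to position $0$ and pass to a limit $\beta$. Then $\beta$ agrees on $[0,\infty)$ with some $\beta'\in M$, and $\beta_{-1}\ne\beta_{p-1}=\beta'_{-1}$.
\end{proof}

The next lemma is the IP van der Waerden theorem of Furstenberg and Weiss~\cite{FW}.

\begin{lemma}\label{lem:IP}
Let $\chi$ be a finite colouring of $\Z$, let $C\subset\Z$ be non-empty and finite, and let $n_1,n_2,\dots$ be integers. There are $t\in\Z$ and a non-empty finite set $I$ of indices such that $\chi$ is constant on $t+nC$, where $n=\sum_{j\in I}n_j$.
\end{lemma}
\begin{proof}
Give $(c_1,\dots,c_L)\in C^L$ the colour $\chi(\sum c_jn_j)$. For large $L$, the Hales--Jewett theorem \cite{HJ} provides a monochromatic combinatorial line: the coordinates outside a non-empty set $I$ are fixed, while those in $I$ share a value that runs through $C$. Take $t=\sum_{j\notin I}c_jn_j$.
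\end{proof}

\section{Preliminaries and proof of Theorem \ref{thm:A}}\label{sec3}

\begin{proposition}\label{prop:lift}
Let $\eta=\eta_1+\dots+\eta_m$, where $\eta_i$ takes values in a finite abelian group and has period $h_i$. Suppose that none of $h_2,\dots,h_m$ lies in $\ell=\R h_1$, and that $\eta_1$ is not fully periodic. Then both orientations of $\ell$ belong to $\ONED(\eta)$.
\end{proposition}
\begin{proof}
Fix either orientation $\bl$, and choose $k\in\Hp(\bl)\setminus\ell$. After replacing $k$ by a positive multiple, there are integers $c_i$ with
\begin{equation}\label{eq:k}
k-c_ih_1\in\Z h_i\qquad(2\le i\le m).
\end{equation}
Let $a\ne a'$ be given by Lemma~\ref{lem:pair} for $\theta=\eta_1$. Both have period $h_1$. We shall find $x,y\in X_\eta$ with $x-y=a-a'$, which proves that $\bl\in\ONED(\eta)$.

By compactness, the closure of $\{(T^{nk}\eta_1,\dots,T^{nk}\eta_m):n\in\Z\}$ contains a tuple $(a,b_2,\dots,b_m)$. Each $b_i$ has period $h_i$, and $z=a+b_2+\dots+b_m$ belongs to $X_\eta$. Fix a finite set $W\subset\Z^2$.

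\begin{claim}\label{cl:IP}
There are positive integers $n_1,n_2,\dots$ such that $T^{nk}a=a'$ on $W$ whenever $n$ is the sum of a non-empty finite subfamily.
\end{claim}

Put $W_1=W$. Given $W_j$, use Lemma~\ref{lem:pair}(ii) to choose $n_j>0$ such that $T^{n_jk}a'=a'$ on $W_j$ and $W+n_jk\subset\Hp(\bl)$. Put $W_{j+1}=W_j\cup(W_j+n_jk)$.

Let $n=n_{j_1}+\dots+n_{j_r}$ with $j_1<\dots<j_r$, and let $g\in W$. Since $g+(n-n_{j_r})k\in W_{j_r}$, we have $a'_{g+nk}=a'_{g+(n-n_{j_r})k}$. By induction on $r$, it follows that $a'_{g+nk}=a'_g$. Also $g+nk\in\Hp(\bl)$, so $a_{g+nk}=a'_{g+nk}$. This proves the claim.\medbreak

Colour $t\in\Z$ by the tuple $((T^{th_1}b_i)|_W)_{2\le i\le m}$. Apply Lemma~\ref{lem:IP} with $C=\{0,c_2,\dots,c_m\}$ and the integers of Claim~\ref{cl:IP}. For the resulting $t$ and $n$, equation \eqref{eq:k} gives
\[
T^{th_1+nk}b_i=T^{(t+nc_i)h_1}b_i=T^{th_1}b_i\quad\text{on }W\qquad(2\le i\le m).
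\]
Since $a$ has period $h_1$, we conclude that
\[
T^{th_1}z-T^{th_1+nk}z=a-T^{nk}a=a-a'\quad\text{on }W.
\]
Both configurations on the left belong to $X_\eta$. Letting $W$ exhaust $\Z^2$ and passing to a convergent subsequence of these pairs gives $x$ and $y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $h_i$ be a period of $\eta_i$. Two maps with parallel periods have a periodic sum. So, by minimality, the $h_i$ are pairwise non-parallel and no $\eta_i$ is fully periodic. (For $m=1$ the latter is our hypothesis.) Thus (a) says that $\ell$ is one of the $m$ distinct lines $\R h_i$.

Condition (c) implies (b), because a half plane contains a translate of each $\ell^t$. Condition (b) implies (a) by Lemma~\ref{lem:diff}(i). It remains to prove (c) for, say, $\ell=\R h_1$. For finite $R$ this is Proposition~\ref{prop:lift}.

For $R=\Z$ we reduce modulo a large integer, as Colle does in \cite{C22}. Let $\sigma=\Delta_{h_2}\cdots\Delta_{h_m}$. The configuration $\sigma\eta=\sigma\eta_1$ takes finitely many values. We show that it is not fully periodic. This is clear if $m=1$. If $m\ge2$ and $\sigma\eta$ is fully periodic, then some multiple $k$ of $h_2$ is a period of $\sigma\eta$. Lemma~\ref{lem:elem}(i), applied to $\Delta_{h_3}\cdots\Delta_{h_m}\eta$, gives
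\[
\Delta_k\Delta_{h_3}\cdots\Delta_{h_m}\eta=0.
\]
By Theorem~\ref{thm:KS}(ii), $\eta$ is then a sum of $m-1$ periodic maps, contrary to minimality.

Choose $N$ so that reduction modulo $N$, denoted by a bar, is injective on $\A$ and on the set of values of $\sigma\eta$. Then $\sigma\bar\eta_1=\overline{\sigma\eta}$ is not fully periodic, so neither is $\bar\eta_1$. Proposition~\ref{prop:lift} applies to $\bar\eta=\bar\eta_1+\dots+\bar\eta_m$. Since $\bar\eta$ is $\eta$ with its letters renamed, (c) follows.\hfill$\Box$

\subsection{Proof of Corollary \ref{cor:A}}

Let $x\ne y$ in $X$ agree on $\Hp(\bl)$, and suppose that $-\bl$ is not one-sided nonexpansive on $X$. Then $-\bl\notin\ONED(x)$. By Theorems~\ref{thm:KS} and~\ref{thm:A}, either $x$ is fully periodic or it is a sum of periodic maps with periods outside $\ell$. In both cases $x$ is annihilated by a product of operators $\Delta_h$ with $h\notin\ell$. The same holds for $y$, and therefore for $x-y$. Lemma~\ref{lem:strip} gives $x=y$, a contradiction.\hfill$\Box$

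\section{Preliminaries and proof of Theorem \ref{thm:B}}\label{sec4}

\emph{Row} $j$ is the set $\Z\times\{j\}$, and we write $\tau=T^{(1,0)}$. For a configuration $\eta$ and a finite set $S$, define the rational vector spaces
\[
V(\eta)=\{f\circ\eta\ :\ f\colon\A(\eta)\to\Q\},\qquad
L_\eta(S)=\sum_{s\in S}T^sV(\eta).
\]
Clearly $\dim V(\eta)=|\A(\eta)|$. The value at $u$ of an element of $L_\eta(S)$ depends only on $(T^u\eta)|_S$, so
\begin{equation}\label{eq:L}
\dim L_\eta(S)\le P_\eta(S).
\end{equation}

The first lemma refines the observation of Kari and Szabados \cite{KS} that low complexity produces an annihilator.

\begin{lemma}\label{lem:ann}
Let $S$ be non-empty and finite, and suppose that $\dim L_\eta(S)\le|S|+|\A(\eta)|-2$.
\begin{enumerate}[(i)]
\item Every element of $V(\eta)$ has a non-trivial annihilator.
\item If $S$ consists of consecutive points of a row, then $\eta$ is periodic.
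\end{enumerate}
\end{lemma}
\begin{proof}
List $S$ in lexicographic order as $s_1<s_2<\cdots$, and add the spaces $T^{s_j}V(\eta)$ one at a time. The first has dimension $|\A(\eta)|$, so some later one fails to increase the dimension. Let $v$ be the column vector whose entries are the indicator configurations of the letters of $\eta$. For some $j\ge2$ and some rational square matrices $B_i$, we then have
\begin{equation}\label{eq:matrix}
\Big(T^{s_j}I-\sum_{i<j}T^{s_i}B_i\Big)v=0.
\end{equation}
Multiplying by the adjugate matrix shows that the determinant annihilates every entry of $v$. The lexicographically largest term of this determinant is $T^{|\A(\eta)|s_j}$, so it is non-zero. This proves (i).

In the situation of (ii), equation \eqref{eq:matrix} says that each letter is determined by the $j-1$ letters to its left. By Lemma~\ref{lem:elem}(ii), all rows have a common period.
\end{proof}

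Given $x,y\in X_\eta$ and $f\colon\A(\eta)\to\Q$, write $d_f=f\circ x-f\circ y$. Let $D(x,y)$ be the vector space of all the $d_f$.

\begin{lemma}\label{lem:count}
Let $x,y\in X_\eta$. Let $\pi$ be a map on $\Pat(S,\eta)$ that takes the same value on $(T^ux)|_S$ and $(T^uy)|_S$ for every $u\in\Z^2$. Then
\[
P_\eta(S)\ge|\pi(\Pat(S,\eta))|+\dim\sum_{s\in S}T^sD(x,y).
\]
\end{lemma}
\begin{proof}
Send each function $F\colon\Pat(S,\eta)\to\Q$ to the configuration
\[
u\longmapsto F((T^ux)|_S)-F((T^uy)|_S).
\]
This is a linear map on a space of dimension $P_\eta(S)$. Its kernel contains every function that factors through $\pi$. Its image contains $T^sd_f$, which is the image of $\gamma\mapsto f(\gamma_s)$. The rank--nullity theorem finishes the proof.
\end{proof}

\subsection{The main steps for the proof of Theorem \ref{thm:B}}\label{steps}

We first exclude a minimal counterexample of order two (Claim~\ref{cl:three}). This step adapts the balanced-set argument of Cyr and Kra \cite{CK} and its use by Szabados \cite{Sz}. It leaves three nonexpansive lines, by Theorem~\ref{thm:A}.

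We then take two configurations that agree on a half plane, and filter $\eta$ by the one-variable polynomial that annihilates their difference. The filter removes at least as many patterns as it removes sites from the window. This descent, for a single scalar encoding and the bound $P_\eta(S)\le|S|$, is the idea that we remember from the announcement of Ho.

That descent alone does not give Theorem~\ref{thm:B}, because the filter may destroy letters or exhaust the window. We therefore filter the whole space $V(\eta)$ and keep its fully periodic elements. Claims~\ref{cl:line} and~\ref{cl:letters} show that, along a suitable line, the number of letters does not drop. Claim~\ref{cl:nonempty} shows that the window survives.

\subsection{Proof of Theorem \ref{thm:B}}

Suppose that there is a pair $(\eta,S)$, with $\eta$ non-periodic and $S$ non-empty, finite and convex, such that
\begin{equation}\label{eq:bad}
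P_\eta(S)\le|S|+|\A(\eta)|-2.
\end{equation}
Among all such pairs, over all finite alphabets, choose one with $|S|$ minimal and, subject to that, with $|\A(\eta)|$ minimal. Write $\A=\A(\eta)$ and $V=V(\eta)$, and rename the letters so that $\A\subset\Z$. In particular $\eta\in V$. Changes of coordinates in $GL_2(\Z)$ preserve all these conditions, and we use them freely.

By the minimality of $|S|$, every non-empty convex set $S_0\subsetneq S$ satisfies
\begin{equation}\label{eq:min}
P_\eta(S)-P_\eta(S_0)\le|S|-|S_0|-1.
\end{equation}
By \eqref{eq:L} and Lemma~\ref{lem:ann}(i), all elements of $V$ have non-trivial annihilators. By Theorem~\ref{thm:KS}, $\eta$ has a $\Z$-minimal periodic decomposition. Its order is at least two, because $\eta$ is non-periodic.

\begin{claim}\label{cl:three}
The set $\NEL(\eta)$ contains at least three lines.
\end{claim}

By Theorem~\ref{thm:A}, it suffices to exclude order two. Suppose that the order is two. Reducing modulo a large integer, we may write $\eta=\eta_1+\eta_2$, where $\eta_1$ and $\eta_2$ take values in a finite cyclic group and have non-parallel periods $h_1$ and $h_2$. Neither summand is fully periodic, since $\eta$ is non-periodic.

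Choose coordinates in which $h_1$ is horizontal. By Lemma~\ref{lem:ann}(ii), $S$ meets at least two rows. After a reflection, we may assume that the bottom row $E$ of $S$ has no more points than the top row of $S$. Put $w=|E|-1$. The horizontal sections of the convex hull of $S$ have length at least $w$. So every row from the bottom to the top of $S$ contains $w$ consecutive points of $S$.

Removing an endpoint of $E$ from $S$ leaves a convex set. By \eqref{eq:min}, in any pattern of $\Pat(S,\eta)$ the letter at either endpoint of $E$ is therefore determined by the remaining letters.

We may assume that $h_2$ points upwards. Lemma~\ref{lem:pair} gives $a\ne a'$ in the closure of $\{T^{nh_2}\eta_1:n\in\Z\}$ that agree on the upper half plane. Since $T^{nh_2}\eta=T^{nh_2}\eta_1+\eta_2$, both $x=a+\eta_2$ and $y=a'+\eta_2$ belong to $X_\eta$. Translate $S$ so that $E$ lies in the highest row on which $x$ and $y$ differ.

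For each $i\in\Z$, the configurations $\tau^ix$ and $\tau^iy$ agree on $S\setminus E$. If they agreed on $S$ for one value of $i$, the determination of the endpoints of $E$ would make them agree on $S$ for $i\pm1$, and hence for all values. This is impossible by the position of $E$. So each pattern $(\tau^ix)|_{S\setminus E}$ has at least two extensions in $\Pat(S,\eta)$. By \eqref{eq:min}, the number of these patterns is at most
\[
P_\eta(S)-P_\eta(S\setminus E)\le w.
\]
In particular $w\ge1$. Each row of $x$ above $E$, up to the top of $S$, now has at most $w$ words of length $w$. These rows are periodic by the Morse--Hedlund theorem. Let $p$ be a common period.

Consider next the row of $x$ that contains $E$. The residue of $i$ modulo $p$ and the letters at positions $i-w,\dots,i-1$ together determine the letter at position $i$. So this row is periodic by Lemma~\ref{lem:elem}(ii). Moving $S$ down one row at a time and repeating this last argument, we find that all lower rows of $x$ are periodic too.

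All rows of $a$ are periodic, so all sufficiently low rows of $\eta_2=x-a$ are periodic. Since $\eta_2$ has the non-horizontal period $h_2$, each of its rows is a translate of one of finitely many of these low rows. Thus $\eta_2$ also has a horizontal period, and it is fully periodic. This contradiction proves the claim.\medbreak

\begin{claim}\label{cl:line}
There is $\ell\in\NEL(\eta)$ such that every element of $V$ with a period in $\ell$ is fully periodic.
\end{claim}

Take distinct lines $\ell_1,\ell_2,\ell_3\in\NEL(\eta)$, and suppose that the assertion fails for both $\ell_1$ and $\ell_2$. Then, for $i=1,2$, some $f_i\circ\eta\in V$ has a period in $\ell_i$ and is not fully periodic. By Theorem~\ref{thm:A}, there are $x\ne y$ in $X_\eta$ that agree on $\Hp(\bl_3)$. The configuration $d_{f_i}$ vanishes on this half plane and has a period outside $\ell_3$. So $d_{f_1}=d_{f_2}=0$.

Let $\rho\colon\A\to\mathcal B$ be the quotient by the equivalence relation generated by the pairs $(x_g,y_g)$, $g\in\Z^2$. We have $d_f=0$ exactly when $f$ factors through $\rho$. Hence
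\[
\dim D(x,y)=|\A|-|\mathcal B|>0,
\]
and $f_1,f_2$ factor through $\rho$. A period of $\zeta=\rho\circ\eta$ would be a period of both $f_1\circ\eta$ and $f_2\circ\eta$, so it would lie in $\ell_1\cap\ell_2=\{0\}$. Thus $\zeta$ is non-periodic. Lemma~\ref{lem:count}, with $\pi$ the letterwise application of $\rho$, gives
\[
P_\zeta(S)\le P_\eta(S)-|\A|+|\mathcal B|\le|S|+|\mathcal B|-2.
\]
This contradicts the minimality of $|\A|$ and proves the claim.\medbreak

From now on, choose coordinates in which the line $\ell$ of Claim~\ref{cl:line} is horizontal. By Theorem~\ref{thm:A}, we can fix $x\ne y$ in $X_\eta$ that agree on the upper half plane. Put $D=D(x,y)$, a non-zero space of finite dimension.

By Lemma~\ref{lem:diff}(ii), applied to each $f\circ\eta$, all elements of $D$ have horizontal periods. So they have a common period $(N,0)$ with $N\ge1$. Let $\Phi\in\Q[z]$ be the monic polynomial of least degree with $\Phi(\tau)D=0$. It divides $z^N-1$, so it is square-free and $\Phi(0)\ne0$. Its degree $n$ is at least $1$.

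For each monic irreducible factor $p$ of $\Phi$, put $\Phi_p=\Phi/p$. The space $\Phi_p(\tau)D$ is non-zero, and its elements vanish on the upper half plane. Let $r_p$ be the highest row on which one of its elements is non-zero. The functions $f$ for which $\Phi_p(\tau)d_f$ vanishes on row $r_p$ form a proper subspace of $\Q^{\A}$. A rational vector space is not a finite union of proper subspaces. We may therefore fix $f$ such that
\begin{equation}\label{eq:generic}
\Phi_p(\tau)d_f\ \text{ is non-zero on row } r_p,\quad\text{for every } p.
\end{equation}
Define
\[
S'=S\cap\big(S-(n,0)\big).
\]
This is a convex proper subset of $S$. The set $S\setminus S'$ has at most $n$ points in each row, and they are consecutive.

\begin{claim}\label{cl:indep}
Let $J\in\Z$, and let $D_J$ be the sum of the spaces $T^{(i,j)}D$ over all $i\in\Z$ and $j\ge J$. The configurations $T^sd_f$, for $s\in S\setminus S'$ below row $J$, are linearly independent modulo $D_J$.
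\end{claim}

A non-trivial relation would have the form
\begin{equation}\label{eq:rel}
\sum_{j<J}Q_j(\tau)\,T^{(0,j)}d_f\in D_J,
\end{equation}
where the sum is finite, the $Q_j$ are not all zero, and each $Q_j$ is a monomial times a polynomial of degree less than $n$. A non-zero $Q_j$ is not divisible by $\Phi$ in $\Q[z^{\pm1}]$. Since $\Phi$ is square-free, some irreducible factor $p$ fails to divide some $Q_j$. Fix this $p$, and let $j_0$ be the least index such that $p\nmid Q_{j_0}$.

Apply $\Phi_p(\tau)$ to \eqref{eq:rel} and restrict to row $r_p-j_0$. The terms with $j<j_0$ vanish, because $\Phi$ divides $\Phi_pQ_j$. The terms with $j>j_0$, and the element of $D_J$, involve only rows above $r_p$ of elements of $\Phi_p(\tau)D$. So they vanish too. What remains is $Q_{j_0}(\tau)\omega=0$, where $\omega$ is row $r_p$ of $\Phi_p(\tau)d_f$. But $p(\tau)\omega=0$ as well, and $p$ is coprime to $Q_{j_0}$. Hence $\omega=0$, which contradicts \eqref{eq:generic} and proves the claim.\medbreak

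\begin{claim}\label{cl:nonempty}
The set $S'$ is non-empty.
\end{claim}

Suppose that $S'$ is empty. Let $E$ be the top row of $S$, and let $J$ be its height. Since $\eta$ is non-periodic, Lemma~\ref{lem:ann}(ii) gives $\dim L_\eta(E)\ge|E|+|\A|-1$. Consider an identity
\[
\sum_{s\in S\setminus E}c_s\,T^s(f\circ\eta)=\sum_{s\in E}T^s(f_s\circ\eta),
\]
with $c_s\in\Q$ and $f_s\colon\A\to\Q$. It is a condition on $S$-patterns, so it also holds with $x$ or $y$ in place of $\eta$. Subtracting these two versions and applying Claim~\ref{cl:indep} shows that every $c_s$ is zero. Therefore
\[
\dim L_\eta(S)\ge\dim L_\eta(E)+|S\setminus E|\ge|S|+|\A|-1.
\]
This contradicts \eqref{eq:L} and \eqref{eq:bad}, and proves the claim.\medbreak

Let $U$ be the subspace of fully periodic elements of $V$. Define a configuration $\xi$ whose letter at $u$ is the tuple consisting of
\begin{itemize}
\item the numbers $(\Phi(\tau)v)_u$, for $v$ in a fixed basis of $V$;
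\item the numbers $v_u$, for $v$ in a fixed basis of $U$.
\end{itemize}
The letter $\xi_u$ is given by a local rule from $\eta_u,\eta_{u+(1,0)},\dots,\eta_{u+(n,0)}$. In particular, $\xi$ has a finite alphabet. If $u\in S'$, these $n+1$ sites lie in $S$ by convexity. So the rule induces a surjection
\[
\pi\colon\Pat(S,\eta)\to\Pat(S',\xi).
\]

The rule gives the same output on $x$ and on $y$. For the first group of coordinates, this holds because $\Phi(\tau)D=0$. For the second, if $f'\circ\eta\in U$, then $d_{f'}$ is fully periodic and vanishes on a half plane, so it is zero.

By Claim~\ref{cl:indep}, with $J$ above the top of $S$, the space $\sum_{s\in S}T^sD$ has dimension at least $|S|-|S'|$. Lemma~\ref{lem:count} and \eqref{eq:bad} now give
\begin{equation}\label{eq:descent}
P_\xi(S')\le P_\eta(S)-|S|+|S'|\le|S'|+|\A|-2.
\end{equation}

\begin{claim}\label{cl:letters}
We have $|\A(\xi)|\ge|\A|$.
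\end{claim}

The space $V(\xi)$ contains $\Phi(\tau)V+U$. Consider the linear surjection
\[
V\to(\Phi(\tau)V+U)/U,\qquad v\mapsto\Phi(\tau)v+U.
\]
If $v$ is in its kernel, then $\Phi(\tau)v$ has a period $(N',0)$. Since $\Phi$ divides $z^N-1$, we get $\Delta_{(N',0)}\Delta_{(N,0)}v=0$. By Lemma~\ref{lem:elem}(i), $v$ has a horizontal period, so $v\in U$ by Claim~\ref{cl:line}. The kernel is thus contained in $U$, and
\[
|\A(\xi)|=\dim V(\xi)\ge(\dim V-\dim U)+\dim U=|\A|,
\]
which proves the claim.\medbreak

By \eqref{eq:descent} and Claim~\ref{cl:letters}, we have $P_\xi(S')\le|S'|+|\A(\xi)|-2$. The set $S'$ is non-empty, convex and smaller than $S$. The minimality of $|S|$ therefore forces $\xi$ to have a period $k$. Since $\Phi(\tau)\eta\in V(\xi)$, it follows that $\Delta_k\Phi(\tau)\eta=0$, and hence that
\[
\Delta_k\Delta_{(N,0)}\eta=0.
\]
By Lemma~\ref{lem:diff}(i), $\eta$ has at most two nonexpansive lines. This contradicts Claim~\ref{cl:three} and completes the proof of Theorem~\ref{thm:B}.\hfill$\Box$

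\end{document}
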